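\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Tt}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\meas}{meas}

\begin{document}

\title{The largest gap in the sequence $\alpha n^2$ modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that for almost every real $\alpha$, the points
  $\alpha n^2$ modulo one, with $n\leq N$, are equidistributed in
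  every arc of length $N^{-2/3+\eps}$. In particular, their largest
  gap is $O(N^{-2/3+\eps})$, whereas discrepancy estimates cannot go
  below $N^{-1/2}$. For the sequence $\alpha n^d$, we obtain an
  exponent larger than $1/2$ for every $d\geq 2$, and an exponent for
  the largest gap which tends to the optimal value $1$ as $d$ grows.
\end{abstract}

\maketitle

\section{Introduction}

The standard way to show that a sequence modulo one visits every short
arc is to estimate its \emph{discrepancy}. For an integer $d\geq 2$, a
real number $\alpha$ and an arc $I$ in $\Tt=\Rr/\Zz$, let
$$
Z_d(\alpha,N;I)=|\{1\leq n\leq N\,\mid\, \alpha n^d \bmod 1\in I\}|.
$$
For almost all $\alpha$, it is classical (see, e.g.,~\cite{baker})
that
\begin{equation}\label{eq-discrepancy}
Z_d(\alpha,N;I)=N|I|+O(N^{1/2+\eps})
\end{equation}
for every $\eps>0$, uniformly in $I$. If $G_d(\alpha,N)$ denotes the
\emph{largest gap}, i.e., the length of the longest open arc $I$ with
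$Z_d(\alpha,N;I)=0$, it follows that
\begin{equation}\label{eq-classical}
G_d(\alpha,N)\ll N^{-1/2+\eps}.
\end{equation}
\par
For $d=2$, the exponent in~\eqref{eq-discrepancy} cannot be lowered,
because quadratic Weyl sums are $\gg\sqrt{N}$ for infinitely many $N$
(Hardy and Littlewood~\cite{hl}). On the other hand, there is no
reason to believe that~\eqref{eq-classical} is sharp. The local
statistics of $\alpha n^2$ are conjectured to be those of independent
random points for almost all $\alpha$ (Rudnick, Sarnak and
Zaharescu~\cite{rsz}), and this suggests a largest gap of size
$N^{-1+o(1)}$. Konyagin, Ruzsa and Schlag~\cite{krs} studied the
largest gap for dilates of general sequences of integers; they
obtained the exponent $1/2$, and left the true order open. The
exponent $1$ is known for lacunary sequences (see Chow and
Technau~\cite{ct}), but we are not aware of any published improvement
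of the exponent in~\eqref{eq-classical}. Our main result gives one.

\begin{theorem}[Squares]\label{th-squares}
  Let $0<\kappa<2/3$. There exists $\eta>0$ such that, for almost all
  $\alpha\in\Rr$, we have
\begin{equation}\label{eq-main}
Z_2(\alpha,N;I)=N|I|\bigl(1+O(N^{-\eta})\bigr)
\end{equation}
for all $N\geq 1$ and all arcs $I$ with $|I|\geq N^{-\kappa}$, where
the implied constant depends only on $\alpha$ and $\kappa$. In
particular, for almost all $\alpha$ and every $\eps>0$, we have
$$
G_2(\alpha,N)\ll N^{-2/3+\eps}.
$$
\end{theorem}

The proof compares the error for one arc with the fourth moment of the
error over all translates of the arc and all $\alpha$. This moment
counts integral points on a family of quadric surfaces, and we bound
it optimally, up to $N^{\eps}$, for $|I|\geq N^{-2/3}$. The same
estimate has the following consequences, where $\|x\|$ is the distance
from $x$ to $\Zz$.

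\begin{corollary}[Inhomogeneous approximation]\label{cor-approx}
Let $0<\kappa<2/3$.
\par
\emph{(1)} For almost all $\alpha$, and then for \emph{every}
$\beta\in\Rr$, the inequality $\|\alpha n^2-\beta\|<n^{-\kappa}$ has
infinitely many solutions $n\geq 1$.
\par
\emph{(2)} The set of $\alpha$ such that
$G_2(\alpha,N)\geq N^{-\kappa}$ for infinitely many $N$ has Hausdorff
dimension at most $4\kappa/(2+\kappa)$.
\end{corollary}

For higher powers we have two results. The first goes
beyond~\eqref{eq-classical} for every degree, and the second shows
that the exponent approaches the best possible value $1$.

\begin{theorem}[Higher powers]\label{th-higher}
\emph{(1)} For $d\geq 3$, the asymptotic formula~\eqref{eq-main} holds
with $Z_d$ in place of $Z_2$, provided that
$$
0<\kappa<\min\Bigl(\frac{2}{3},\ 1-\frac{3}{4\sqrt{d}}\Bigr).
$$
\par
\emph{(2)} For $d\geq 5$ and almost all $\alpha$, we have
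$$
G_d(\alpha,N)\ll N^{-1+2/\sqrt{d}},
$$
where the implied constant depends only on $\alpha$ and $d$.
\end{theorem}

The limit in (1) is $0.566\ldots$ for $d=3$, $5/8$ for $d=4$,
$0.664\ldots$ for $d=5$ and $2/3$ for $d\geq 6$. We do not reach the
expected exponent $1$ for any fixed $d$; Remark~\ref{rm-limit}
explains why $2/3$ is the limit of our approach for squares.

\begin{remark}
  The difficulty lies in the uniformity with respect to the position
  of the arc. For a \emph{fixed} $\beta$, a variance estimate gives
  $\min_{n\leq N}\|\alpha n^2-\beta\|\ll N^{-1+\eps}$ outside a null
  set which depends on $\beta$. For $\beta=0$,
  Zaharescu~\cite{zaharescu} obtained the bound $N^{-4/7+\eps}$ for
  every $\alpha$. The results on pair correlations of Rudnick and
  Sarnak~\cite{rs}, and on long-range triple correlations of Technau
  and Walker~\cite{tw}, concern the second and third moments over the
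  position of the arc.
\end{remark}

We write $e(z)=e^{2i\pi z}$, and $\tau$ denotes the divisor function.
The number $\eps>0$ is arbitrarily small and may change from line to
line. Implied constants may depend on $\eps$ and $d$.

\section{From moments to all arcs}\label{sec-moments}

We start with a deterministic inequality. It is a variant of the
sliding argument of Fouvry, Kowalski and Michel~\cite{fkm}, with a
fourth moment, and with monotonicity replacing the boundedness of the
summands.
\par
Given $x_1$, \ldots, $x_N$ in $\Tt$, $\beta\in\Tt$ and
$0<\delta\leq 1$, we define
$$
E(\beta,\delta)=|\{n\leq N\,\mid\, x_n\in[\beta,\beta+\delta)\}|-N\delta,
\qquad
\mathcal{M}(\delta)=\int_{\Tt}E(\beta,\delta)^4d\beta.
$$

\begin{lemma}\label{lm-slide}
  Let $0<\delta\leq 1/2$ and $0<\rho\leq 1$, and put
  $\delta_{\pm}=(1\pm\rho/2)\delta$. If
  $|E(\beta_0,\delta)|\geq\rho N\delta$ for some $\beta_0$, then
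$$
\mathcal{M}(\delta_+)+\mathcal{M}(\delta_-)\geq
\frac{\rho^5N^4\delta^5}{32}.
$$
\end{lemma}

\begin{proof}
  Suppose first that $E(\beta_0,\delta)\geq\rho N\delta$. For
  $\beta\in[\beta_0-\rho\delta/2,\beta_0]$, the arc
  $[\beta,\beta+\delta_+)$ contains $[\beta_0,\beta_0+\delta)$, and
  hence $E(\beta,\delta_+)\geq\rho N\delta/2$. Suppose next that
  $E(\beta_0,\delta)\leq-\rho N\delta$. For
  $\beta\in[\beta_0,\beta_0+\rho\delta/2]$, the arc
  $[\beta,\beta+\delta_-)$ is contained in
  $[\beta_0,\beta_0+\delta)$, and hence
  $E(\beta,\delta_-)\leq-\rho N\delta/2$. In either case, we conclude
  by integrating over these values of $\beta$.
\end{proof}

\section{A criterion for dilated sequences}\label{sec-criterion}

We now take $x_n=\alpha a_n$, where $(a_n)$ is a sequence of integers,
and write $E_{\alpha,N}$ and $\mathcal{M}_{\alpha,N}$ for the
corresponding functions. For $H$, $N\geq 1$, let $J(H,N)$ be the
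number of solutions of the system
\begin{equation}\label{eq-system}
h_1+h_2=h_3+h_4,\qquad
h_1a_{n_1}+h_2a_{n_2}=h_3a_{n_3}+h_4a_{n_4}
\end{equation}
in integers with $H\leq h_i<2H$ and $1\leq n_i\leq N$.

\begin{definition}[Condition $\mathcal{J}(\sigma)$]
  Let $1\leq\sigma<2$. The sequence $(a_n)$ \emph{satisfies
    $\mathcal{J}(\sigma)$} if, for every $\eps>0$ and all $H$,
  $N\geq 1$, we have
$$
J(H,N)\ll (HN)^{\eps}(H^2N^2+H^3N^{\sigma}).
$$
\end{definition}

The first term accounts for the diagonal solutions. The solutions with
$n_1=n_2=n_3=n_4$ show that one cannot take $\sigma<1$.

\begin{proposition}\label{pr-criterion}
  Assume that $(a_n)$ satisfies $\mathcal{J}(\sigma)$, and let
  $\kappa_0=\min(2/3,1-\sigma/4)$.
\par
\emph{(1)} For $N\geq 1$ and $0<\delta\leq 1$, we have
\begin{equation}\label{eq-fourth}
\int_0^1\mathcal{M}_{\alpha,N}(\delta)d\alpha\ll
(N/\delta)^{\eps}\bigl((N\delta)^2+\delta N^{\sigma}\bigr).
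\end{equation}
\par
\emph{(2)} Let $0<\kappa<\kappa_0$ and $\eta=(\kappa_0-\kappa)/4$. For
almost all $\alpha$, we have
$$
|\{n\leq N\,\mid\,\alpha a_n\bmod 1\in I\}|=N|I|\bigl(1+O(N^{-\eta})\bigr)
$$
uniformly for $N\geq 1$ and for arcs with $|I|\geq N^{-\kappa}$.
\end{proposition}

\begin{proof}
(1) In $L^2(\Tt^2)$, we have the Fourier expansion
$$
E_{\alpha,N}(\beta,\delta)=\sum_{h\not=0}\gamma_h\sum_{n\leq N}
e(h(\alpha a_n-\beta)),\qquad |\gamma_h|\leq\min(\delta,|h|^{-1}).
$$
By orthogonality, the part with $H\leq h<2H$ has norm at most
$\min(\delta,H^{-1})J(H,N)^{1/4}$ in $L^4(\Tt^2)$. The terms with
$h<0$ are the complex conjugates of those with $h>0$. Summing over
powers of two, we find that the $L^4$-norm of
$E_{\alpha,N}(\beta,\delta)$ is
\begin{multline*}
\ll\sum_{H=2^j}\min(\delta,H^{-1})(HN)^{\eps}
\bigl((HN)^{1/2}+H^{3/4}N^{\sigma/4}\bigr)\\
\ll (N/\delta)^{\eps}\bigl((N\delta)^{1/2}+\delta^{1/4}N^{\sigma/4}\bigr)
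\end{multline*}
for $\eps<1/4$, which is~\eqref{eq-fourth}.
\par
(2) By periodicity, we may assume that $\alpha\in[0,1]$. For $N$
large, put
$$
\rho=N^{-\eta},\qquad \delta=N^{-\kappa-\eta}=N^{-\kappa_0+3\eta}.
$$
By Lemma~\ref{lm-slide} and~\eqref{eq-fourth}, we have
\begin{equation}\label{eq-good}
\sup_{\beta}|E_{\alpha,N}(\beta,\delta)|\leq\rho N\delta
\end{equation}
for all $\alpha$ outside a set of measure
$$
\ll N^{\eps}\rho^{-5}\bigl(N^{-2}\delta^{-3}+N^{\sigma-4}\delta^{-4}\bigr)
\ll N^{\eps+5\eta}(N^{-9\eta}+N^{-12\eta})\ll N^{-3\eta}.
$$
\par
Let $N_j=\lceil j^{1/\eta}\rceil$. The Borel--Cantelli lemma shows
that, for almost all $\alpha$, the bound~\eqref{eq-good} holds for
$N=N_j$ as soon as $j$ is large enough. An arc $I$ contains
$|I|/\delta+O(1)$ disjoint arcs of length $\delta$, and is covered by
$|I|/\delta+O(1)$ such arcs. This gives the asymptotic formula for
$N=N_j$ and $|I|\gg N_j^{-\kappa}$. The general case follows, since
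the counting function is non-decreasing in $N$ and
$N_{j+1}/N_j=1+O(N_j^{-\eta})$.
\end{proof}

\section{Counting solutions: the quadratic case}\label{sec-squares}

Theorem~\ref{th-squares} follows from Proposition~\ref{pr-criterion}
and the next statement.

\begin{proposition}\label{pr-squares}
The sequence $a_n=n^2$ satisfies $\mathcal{J}(4/3)$.
\end{proposition}

For fixed $h_1$, \ldots, $h_4$, the system~\eqref{eq-system} defines a
quadric surface. The uniform bound $N^{2+\eps}$ for the number of its
points only recovers~\eqref{eq-classical}, so we must exploit the size
of the coefficients. We cut the surface by planes of small height, as
in Heath-Brown~\cite{hb}, and we cover each real conic by a few convex
bodies of small volume, as in Browning and Heath-Brown~\cite{bhb2}.
The arithmetic factors which appear in the bounds for individual
quadrics will be handled on average, using the linear equation
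in~\eqref{eq-system}.
\par
For a ternary quadratic form $q$ with integral symmetric matrix $M$,
we put $\Delta(q)=|\det M|$, and we denote by $D(q)$ the greatest
common divisor of the $2\times 2$ minors of $M$. Both are invariant
under $\mathrm{GL}_3(\Zz)$.

\begin{lemma}[Points on conics]\label{lm-conic}
  Assume that $\Delta(q)\not=0$. A symmetric convex body
  $\mathcal{K}\subset\Rr^3$ of volume $V$ contains
$$
\ll\tau(\Delta(q))\Bigl(1+\frac{V^{1/3}D(q)^{1/2}}{\Delta(q)^{1/3}}\Bigr)
$$
primitive integral zeros of $q$, where the implied constant is
absolute.
\end{lemma}

\begin{proof}
  For a box $|x_i|\leq R_i$ with $R_i\geq 1$, this is a theorem of
  Browning and Heath-Brown~\cite[Th.~6]{bhb1}. In general, if
  $\mathcal{K}\cap\Zz^3$ lies in a plane, there are at most four
  primitive zeros in $\mathcal{K}$. Otherwise, the successive minima
  $\mu_i$ of $\mathcal{K}$ are at most $1$, and in a reduced basis of
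  $\Zz^3$ the body is contained in a box with $R_i\asymp\mu_i^{-1}$.
  Minkowski's second theorem gives $R_1R_2R_3\ll V$.
\end{proof}

It is convenient to change the signs of $h_3$ and $h_4$. For
$H\geq 1/2$, let $\mathcal{H}$ be the set of primitive vectors
$h\in\Zz^4$ such that
$$
h_1+h_2+h_3+h_4=0,\qquad H\leq h_1,\ h_2,\ -h_3,\ -h_4\leq 2H.
$$
Note that no prime divides three of the coordinates of such a vector.
We write $Q_h(x)=\sum h_ix_i^2$. For a primitive vector $c\in\Zz^4$,
with Euclidean norm $|c|$, the lattice
$$
\Lambda_c=\{x\in\Zz^4\,\mid\, c\cdot x=0\}
$$
has rank $3$ and covolume $|c|$. We denote by $q_{h,c}$ the
restriction of $Q_h$ to $\Lambda_c$, and put $D(h,c)=D(q_{h,c})$.

\begin{lemma}[Plane sections]\label{lm-section}
  Let $h\in\mathcal{H}$ be such that $h_1h_2h_3h_4$ is not a square.
  Let $B\geq 1$, and let $c$ be primitive with $|c|\ll B$. The number
  of primitive $x\in\Lambda_c$ with $Q_h(x)=0$ and $|x|\leq 2B$ is
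$$
\ll (HB)^{\eps}\Bigl(1+\frac{B\,D(h,c)^{1/2}}{H|c|}\Bigr).
$$
\end{lemma}

\begin{proof}
  Suppose first that $q_{h,c}$ is singular. Since $Q_h$ is not, the
  radical of $q_{h,c}$ is a line. A rational zero outside this line
  would span with it a totally isotropic plane. Then $Q_h$ would be a
  sum of two hyperbolic planes over $\Qq$, and its determinant would
  be a square. Hence there are at most two primitive zeros in this
  case.
\par
Now let $\Delta=\Delta(q_{h,c})\geq 1$. In suitable orthonormal
coordinates on the real span of $\Lambda_c$, we have
$$
Q_h=\lambda_1y_1^2+\lambda_2y_2^2+\lambda_3y_3^2,\qquad
|\lambda_1\lambda_2\lambda_3|=\Delta|c|^{-2}.
$$
By Cauchy's interlacing theorem, we may assume that $-\lambda_1$ and
$\lambda_3$ lie in $[H,2H]$, and that $|\lambda_2|\leq 2H$. In
particular,
\begin{equation}\label{eq-lambda}
|\lambda_2|\asymp\frac{\Delta}{H^2|c|^2},\qquad \Delta\ll H^3|c|^2.
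\end{equation}
\par
Put
$$
u=\lambda_3^{1/2}y_3+|\lambda_1|^{1/2}y_1,\qquad
v=\lambda_3^{1/2}y_3-|\lambda_1|^{1/2}y_1.
$$
The zeros that we count satisfy $uv=-\lambda_2y_2^2$, and therefore
$$
|uv|\leq T=4|\lambda_2|B^2,\qquad |u|,|v|\leq 4BH^{1/2},\qquad
|y_2|\leq 2B.
$$
Up to exchanging $u$ and $v$, each of them lies in one of the boxes
$$
|u|\leq U,\qquad |v|\leq 2T/U,\qquad |y_2|\leq 2B,
$$
where $U=2^jT^{1/2}$ with $j\geq 0$ and $U\ll BH^{1/2}$.
By~\eqref{eq-lambda}, there are $O(\log(4HB))$ boxes. In coordinates
given by a basis of $\Lambda_c$, each has volume
$$
V\ll\frac{TB}{H|c|}\ll\frac{\Delta B^3}{H^3|c|^3}.
$$
We apply Lemma~\ref{lm-conic} to each box. The powers of $\Delta$
cancel, and $\tau(\Delta)\ll (HB)^{\eps}$.
\end{proof}

It remains to control $D(h,c)$.

\begin{lemma}\label{lm-minors}
For $H\geq 1/2$ and $C\geq 1$, we have
$$
\sum_{h\in\mathcal{H}}\sum_{c}\frac{D(h,c)^{1/2}}{|c|}\ll
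C^{\eps}(H^3C^3+H^4C),
$$
where $c$ runs over primitive vectors with $|c|\leq C$ and with at
least two non-zero coordinates.
\end{lemma}

\begin{proof}
We first claim that $D=D(h,c)$ satisfies
\begin{equation}\label{eq-divides}
D\mid h_1h_2h_3h_4,\qquad
D\mid h_ih_jc_kc_l\quad\text{ if }\{i,j,k,l\}=\{1,2,3,4\}.
\end{equation}
Write $\Zz^4=\Lambda_c\oplus\Zz b$ with $c\cdot b=1$. In an adapted
basis, the matrix of $Q_h$ is obtained by bordering the matrix $M$ of
$q_{h,c}$ with an integral vector $w$ and an integer $t$. Thus
$$
h_1h_2h_3h_4=t\det M-w^{\mathsf{T}}\mathrm{adj}(M)w,
$$
which is a multiple of $D$.
\par
Next, $Q_h$ induces a bilinear form on $\bigwedge^2\Zz^4$. If $(e_i)$
is the standard basis, the vectors $e_i\wedge e_j$ with $i<j$ are
orthogonal for this form, with squares $h_ih_j$. The restriction of
the form to $\bigwedge^2\Lambda_c$ has a matrix made of $2\times 2$
minors of $M$, so all its values are multiples of $D$. The
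decomposition of $\Zz^4$ shows that $\bigwedge^2\Lambda_c$ is the
kernel of the contraction with $c$. It therefore contains
\begin{gather*}
c_1\,e_2\wedge e_3-c_2\,e_1\wedge e_3+c_3\,e_1\wedge e_2,\\
c_1\,e_2\wedge e_4-c_2\,e_1\wedge e_4+c_4\,e_1\wedge e_2.
\end{gather*}
The pairing of these two elements is $h_1h_2c_3c_4$,
and~\eqref{eq-divides} follows by permuting the indices.
\par
Now fix $c$, with exactly $z\leq 2$ vanishing coordinates. Let $P$ be
the absolute value of the product of the non-zero $c_i$, and let $R$
be the product of the $|h_i|$ for which $c_i=0$. Then $D\mid PR$.
Indeed, if $z=0$, then $D$ divides $Ph_ih_j$ for all $i\not=j$, and
the six products $h_ih_j$ have no common prime factor. If $z=1$, say
$c_4=0$, then $D$ divides $Ph_4h_i$ for $i\leq 3$, and
$\gcd(h_1,h_2,h_3)=1$. If $z=2$, the assertion is part
of~\eqref{eq-divides}. Since $D$ also divides $h_1h_2h_3h_4$, we get
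$$
D\leq (2H)^zg_1g_2g_3g_4,\qquad g_i=\gcd(h_i,P).
$$
\par
Any three coordinates determine $h\in\mathcal{H}$, and
$\sum_{1\leq m\leq 2H}\gcd(m,P)\leq 2H\tau(P)$. Hence
$$
\sum_{h\in\mathcal{H}}D(h,c)^{1/2}\leq (2H)^{z/2}
\sum_{h\in\mathcal{H}}(g_1g_2+g_3g_4)\ll H^{3+z/2}C^{\eps}.
$$
The sum of $|c|^{-1}$ over the vectors with a given $z\leq 2$ is
$O(C^{3-z})$. The total is therefore
$$
\ll C^{\eps}(H^3C^3+H^{7/2}C^2+H^4C),
$$
where the middle term is the geometric mean of the other two.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr-squares}]
  For $H\geq 1/2$ and $B\geq 1$, let $J^*(H,B)$ be the number of pairs
  $(h,x)$ where $h\in\mathcal{H}$ and $x$ is a primitive zero of $Q_h$
  with $1\leq x_i\leq B$. Extracting common factors, we have
$$
J(H,N)\leq\sum_{g\leq 2H}\sum_{m\leq N}J^*(H/g,N/m).
$$
It is thus enough to prove that
\begin{equation}\label{eq-primitive}
J^*(H,B)\ll (HB)^{\eps}(H^2B^2+H^3B^{4/3}),
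\end{equation}
since the resulting sums over $g$ and $m$ converge.
\par
There are $O(H^2)$ squares up to $16H^4$, so by the divisor bound
there are $O(H^{2+\eps})$ vectors $h\in\mathcal{H}$ for which
$h_1h_2h_3h_4$ is a square. Let $S(t)=\sum_{n\leq B}e(tn^2)$. By
H\"older's inequality, the number of $x$ for each of these is at most
$$
\int_0^1\prod_{i=1}^4|S(h_it)|dt\leq\int_0^1|S(t)|^4dt\ll B^{2+\eps},
$$
and their contribution is acceptable.
\par
For the other $h$, we use Siegel's lemma: every $x$ that we count
belongs to $\Lambda_c$ for some primitive $c$ with $|c|\leq C$, where
$C\asymp B^{1/3}$. As all $x_i$ are non-zero, $c$ has at least two
non-zero coordinates. By Lemmas~\ref{lm-section} and~\ref{lm-minors},
the contribution of these $h$ is
$$
\ll (HB)^{\eps}\Bigl(H^3C^4+\frac{B}{H}(H^3C^3+H^4C)\Bigr),
$$
which gives~\eqref{eq-primitive}.
\end{proof}

This completes the proof of Theorem~\ref{th-squares}, and we turn to
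its corollary.

\begin{proof}[Proof of Corollary~\ref{cor-approx}]
  (1) By Theorem~\ref{th-squares}, the number of $n\leq N$ with
  $\|\alpha n^2-\beta\|<N^{-\kappa}$ tends to infinity with $N$, and
  each of them is a solution.
\par
(2) For $N$ a power of two, put $\delta=N^{-\kappa}/8$ and let
$\mathcal{B}_N$ be the set of $\alpha\in\Tt$ with
$G_2(\alpha,N)\geq 4\delta$. Since the largest gap is non-increasing
in $N$, each $\alpha$ in the statement belongs, modulo one, to
infinitely many of these sets.
\par
If $\alpha'$ is within $\delta N^{-2}$ of $\mathcal{B}_N$, then
$G_2(\alpha',N)\geq 2\delta$. Hence
$E_{\alpha',N}(\beta,\delta)=-N\delta$ on a set of measure at least
$\delta$, and $\mathcal{M}_{\alpha',N}(\delta)\geq N^4\delta^5$.
By~\eqref{eq-fourth} with $\sigma=4/3$, these $\alpha'$ form a set of
measure $\ll N^{-2+\eps}\delta^{-3}$. It follows that $\mathcal{B}_N$
is covered by $O(N^{4\kappa+\eps})$ arcs of length $N^{-2-\kappa}$.
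The series $\sum_{N=2^j}N^{4\kappa+\eps-s(2+\kappa)}$ converges for
$s>4\kappa/(2+\kappa)$ and $\eps$ small, which gives the bound for the
dimension.
\end{proof}

\begin{remark}\label{rm-limit}
  For squares, no other moment taken over all $(\alpha,\beta)$ gives a
  larger exponent in the argument of Section~\ref{sec-moments}. With a
  moment of order $k\geq 2$ and $\delta\leq 1/2$, one would need
$$
\int_{\Tt^2}|E_{\alpha,N}(\beta,\delta)|^kd\alpha\, d\beta
=o\bigl(\delta(N\delta)^k\bigr).
$$
The points $\alpha n^2-\beta$ are pairwise independent, so the second
moment equals $N\delta(1-\delta)$, and the integral is
$\gg(N\delta)^{k/2}$. The region $0\leq\alpha\leq\delta/(4N^2)$,
$-\delta/2\leq\beta\leq 0$ shows that it is also
$\gg N^{k-2}\delta^2$. For $\delta=N^{-\kappa}$, we therefore need
$\kappa<\min(k/(k+2),2/(k-1))$. This minimum is largest at $k=4$,
where it equals $2/3$.
\end{remark}

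\section{Counting solutions: higher powers}\label{sec-higher}

For $d\geq 3$, we use the following theorem of
Salberger~\cite{salberger}: on a surface
$b_1x_1^d+\cdots+b_4x_4^d=0$ in $\mathbf{P}^3$, with non-zero rational
coefficients, the number of rational points of height at most $B$
which lie on no line of the surface is $O(B^{3/\sqrt{d}+\eps}+B)$,
uniformly in the coefficients.

\begin{proposition}\label{pr-higher}
  For $d\geq 3$, the sequence $a_n=n^d$ satisfies
  $\mathcal{J}(\sigma)$ with $\sigma=\max(1,3/\sqrt{d})$.
\end{proposition}

Together with Proposition~\ref{pr-criterion}, this proves the first
part of Theorem~\ref{th-higher}.

\begin{proof}
  There are $O(H^3)$ solutions of the linear equation
  in~\eqref{eq-system}. For each of them, Salberger's bound, summed
  over the greatest common divisor of the $n_i$, shows that
  $O(N^{\sigma+\eps})$ solutions $(n_1,\ldots,n_4)$ lie on no line of
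  the surface.
\par
Now consider a solution lying on a line. The coordinates restrict to
four non-zero binary linear forms on this line, which are not all
proportional. The $d$-th powers of at most $d+1$ pairwise
non-proportional binary linear forms are linearly independent. Since
$d+1\geq 4$, our four forms split into two proportional pairs, and the
terms of the equation cancel within each pair. Up to exchanging the
indices $3$ and $4$, positivity then forces
$$
h_1n_1^d=h_3n_3^d,\qquad h_2n_2^d=h_4n_4^d.
$$
By the divisor bound, these equations have $O((HN)^{2+\eps})$
solutions in all eight variables.
\end{proof}

\section{An improvement for large degree}\label{sec-large}

An arc which is missed by the first $N$ terms is also missed by every
shorter initial segment. When $d$ is large, segments of different
lengths depend on $\alpha$ at very different scales, and their savings
can be multiplied. We do this with nested dyadic intervals, a device
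familiar from the study of lacunary sequences (see, e.g.,~\cite{ps}).
The input is a variance estimate on short intervals of $\alpha$.

\begin{lemma}\label{lm-local}
  Let $2\leq K\leq M$, let $\beta\in\Rr$, and let $U\subset\Rr$ be an
  interval of length $W$. The set of $\alpha\in U$ such that
  $\|\alpha n^d-\beta\|\geq 1/K$ for all $n\leq M$ has measure
$$
\ll W\Bigl(\frac{K(\log M)^2}{M}+\frac{K}{WM^d}\Bigr),
$$
where the implied constant depends only on $d$.
\end{lemma}

\begin{proof}
  Let $A$ be the set of integers in $(M/2,M]$. The function
  $\varphi(x)=K\max(0,1-K\|x\|)$ has mean $1$, and its Fourier
  coefficients satisfy $|\hat{\varphi}(h)|\leq\min(1,K^2/h^2)$. On the
  set in question, the sum
$$
Y(\alpha)=\frac{1}{|A|}\sum_{h\not=0}\hat{\varphi}(h)\sum_{n\in A}
e(h(\alpha n^d-\beta))
$$
equals $-1$. It is therefore enough to bound the integral of $|Y|^2$
over $U$.
\par
We split the sum dyadically in $|h|$, and majorize the characteristic
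function of $U$ by a Fej\'er kernel whose Fourier transform is
supported in $[-1/W,1/W]$. This gives
\begin{equation}\label{eq-local}
\Bigl(\int_U|Y(\alpha)|^2d\alpha\Bigr)^{1/2}\ll\frac{W^{1/2}}{M}
\sum_{H=2^j}\min\Bigl(1,\frac{K^2}{H^2}\Bigr)R(H)^{1/2},
\end{equation}
where $R(H)$ counts the integers $h$, $h'\in[H,2H)$ and $n$, $n'\in A$
such that $|hn^d-h'(n')^d|\leq 1/W$. These satisfy
$$
\Bigl|\frac{h}{h'}-\Bigl(\frac{n'}{n}\Bigr)^d\Bigr|\leq
\theta=\frac{2^d}{WHM^d}.
$$
\par
We count them as in the spacing lemma of Fouvry and Iwaniec~\cite{fi}.
Fix $g=\gcd(h,h')$ and $m=\gcd(n,n')$, and put $X_1=(2H/g)^2$ and
$X_2=(M/m)^2$. The pairs $(h,h')$ give at most $X_1$ fractions, which
are distinct and $X_1^{-1}$-spaced. The pairs $(n,n')$ give at most
$X_2$ numbers $(n'/n)^d$, which are distinct and spaced by
$\gg X_2^{-1}$. The number of solutions with these values of $g$ and
$m$ is thus
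$$
\ll\min(X_1,X_2)+\theta X_1X_2\leq (X_1X_2)^{1/2}+\theta X_1X_2.
$$
Summing over $g$ and $m$, we obtain
$$
R(H)\ll HM(\log 2H)(\log M)+\frac{HM^2}{WM^d},
$$
and the lemma follows from~\eqref{eq-local}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-higher} (2)]
  We may assume that $\alpha\in[0,1)$. Let $N$ be a large power of
  two, and put $K=N^{1-2/\sqrt{d}}$. For $\beta\in\Rr$, let
$$
\mathcal{E}(\beta)=\{\alpha\in[0,1)\,\mid\,
\|\alpha n^d-\beta\|\geq 2/K\text{ for all }n\leq N\}.
$$
If $G_d(\alpha,N)\geq 6/K$, then $\alpha\in\mathcal{E}(i/K)$ for some
integer $i$ with $0\leq i\leq K$. We will show that
\begin{equation}\label{eq-empty}
\meas\mathcal{E}(\beta)\ll N^{-1+\eps}
\end{equation}
uniformly in $\beta$. The set where $G_d(\alpha,N)\geq 6/K$ then has
measure $\ll N^{-2/\sqrt{d}+\eps}$, and the result follows from the
Borel--Cantelli lemma and the monotonicity of $G_d(\alpha,N)$ in $N$.
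\par
Let $r=\lfloor\sqrt{d}\rfloor$. For $0\leq j\leq r$, put
$M_j=N^{1-2j/d}$, so that $K\leq M_j\leq N$, and let $W_j$ be the
integral power of two such that
$$
\frac{1}{2KM_j^d}<W_j\leq\frac{1}{KM_j^d}.
$$
Let $\mathcal{E}_j$ be the union of the dyadic intervals of length
$W_j$ which meet $\mathcal{E}(\beta)$. With $W_{r+1}=1$ and
$\mathcal{E}_{r+1}=[0,1)$, we have
$$
\mathcal{E}(\beta)\subset\mathcal{E}_0\subset\mathcal{E}_1\subset\cdots
\subset\mathcal{E}_{r+1}.
$$
\par
For $j\leq r$, every $\alpha\in\mathcal{E}_j$ satisfies
$\|\alpha n^d-\beta\|\geq 1/K$ for all $n\leq M_j$. Moreover, we have
$$
\frac{K}{W_{j+1}M_j^d}\leq\frac{2K}{M_j}.
$$
This is clear for $j=r$, while for $j<r$ the left-hand side is at most
$2K^2/N^2$. Applying Lemma~\ref{lm-local} with $M=M_j$ to each of the
intervals of length $W_{j+1}$ which make up $\mathcal{E}_{j+1}$, we
get
$$
\meas\mathcal{E}_j\ll (\log N)^2\frac{K}{M_j}\meas\mathcal{E}_{j+1}.
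$$
Multiplying these inequalities gives
$\meas\mathcal{E}(\beta)\ll N^{-s+\eps}$, where
$$
s=\sum_{j=0}^r\Bigl(\frac{2}{\sqrt{d}}-\frac{2j}{d}\Bigr)\geq
\int_0^{\sqrt{d}}\Bigl(\frac{2}{\sqrt{d}}-\frac{2t}{d}\Bigr)dt=1.
$$
This proves~\eqref{eq-empty}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{baker} R.~C. Baker, \emph{Metric number theory and the large
    sieve}, J. London Math. Soc. (2) 24 (1981), 34--40.

\bibitem{bhb1} T.~D. Browning and D.~R. Heath-Brown, \emph{Counting
    rational points on hypersurfaces}, J. reine angew. Math. 584
  (2005), 83--115.

\bibitem{bhb2} T.~D. Browning and D.~R. Heath-Brown, \emph{Counting
    rational points on quadric surfaces}, Discrete Analysis 2018,
  Paper No.~15.

\bibitem{ct} S. Chow and N. Technau, \emph{Dispersion and Littlewood's
    conjecture}, Adv. Math. 447 (2024), 109697.

\bibitem{fi} \'E. Fouvry and H. Iwaniec, \emph{Exponential sums with
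    monomials}, J. Number Theory 33 (1989), 311--333.

\bibitem{fkm} \'E. Fouvry, E. Kowalski and Ph. Michel, \emph{The
    sliding-sum method for short exponential sums}, arXiv preprint
  (2013).

\bibitem{hl} G.~H. Hardy and J.~E. Littlewood, \emph{Some problems of
    Diophantine approximation, II}, Acta Math. 37 (1914), 193--239.

\bibitem{hb} D.~R. Heath-Brown, \emph{The density of rational points
    on cubic surfaces}, Acta Arith. 79 (1997), 17--30.

\bibitem{krs} S.~V. Konyagin, I.~Z. Ruzsa and W. Schlag, \emph{On
    uniformly distributed dilates of finite integer sequences},
  J. Number Theory 82 (2000), 165--187.

\bibitem{ps} Y. Peres and W. Schlag, \emph{Two Erd\H{o}s problems on
    lacunary sequences: chromatic number and Diophantine
    approximation}, Bull. London Math. Soc. 42 (2010), 295--300.

\bibitem{rs} Z. Rudnick and P. Sarnak, \emph{The pair correlation
    function of fractional parts of polynomials}, Comm. Math. Phys.
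  194 (1998), 61--70.

\bibitem{rsz} Z. Rudnick, P. Sarnak and A. Zaharescu, \emph{The
    distribution of spacings between the fractional parts of
    $n^2\alpha$}, Invent. Math. 145 (2001), 37--57.

\bibitem{salberger} P. Salberger, \emph{Counting rational points on
    projective varieties}, Proc. London Math. Soc. 126 (2023),
  1092--1133.

\bibitem{tw} N. Technau and A. Walker, \emph{On the triple
    correlations of fractional parts of $n^2\alpha$}, Canad. J. Math.
  74 (2022), 1347--1384.

\bibitem{zaharescu} A. Zaharescu, \emph{Small values of
    $n^2\alpha \pmod 1$}, Invent. Math. 121 (1995), 379--388.

\end{thebibliography}

\end{document}
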